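\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\AK}{\mathbf{A}_K}
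\newcommand{\of}{\mathfrak{o}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\dfr}{\mathfrak{d}}
\newcommand{\Np}{\mathfrak{N}\mathfrak{p}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\If}{\mathfrak{I}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\xb}{\boldsymbol{x}}
\newcommand{\zb}{\boldsymbol{z}}
\newcommand{\hb}{\boldsymbol{h}}
\newcommand{\eb}{\boldsymbol{e}}
\newcommand{\ub}{\boldsymbol{u}}
\newcommand{\vb}{\boldsymbol{v}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\gb}{\boldsymbol{\gamma}}
\newcommand{\tb}{\boldsymbol{\theta}}
\newcommand{\df}{\,\mathrm{d}}

\begin{document}

\title{Manin's conjecture and the circle method on nonabelian torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

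\begin{abstract}
We establish Manin's conjecture, with Peyre's constant and equidistribution, for smooth zero loci of tautological vector bundles on Grassmannians, toric varieties, quiver moduli spaces and other GIT quotients over number fields, provided that the number of variables of each kind is large. The main tool is a version of Birch's theorem that holds in boxes of every shape, after the removal of one fixed subvariety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Does Manin's conjecture persist when one imposes a few equations?

\smallskip

Let $X$ be a smooth projective variety over a number field $K$ with big anticanonical class, and suppose that $\Pic X_{\overline K}\cong\ZZ^r$ with trivial Galois action. An adelic metric on $\omega_X^{-1}$ defines a height $H$ and, under mild assumptions, a Tamagawa measure $\tau_H$ on $X(\AK)$. The conjecture of Manin~\cite{FMT89}, in the form that Peyre gave to it~\cite{Pey95,Pey03}, predicts that
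\begin{equation}\label{eq:manin}
\sum_{\substack{x\in U(K)\\ H(x)\le B}} f(x)=\Big(\alpha(X)\int_{X(\AK)}f\df\tau_H+o(1)\Big)B(\log B)^{r-1}
\end{equation}
as $B\to\infty$, for every continuous function $f$ on $X(\AK)$. Here $\alpha(X)$ is the effective cone constant, and $U$ is the complement of an exceptional set. In general that set is only thin, but in this article it will be closed. The case $f=1$ counts points, and the general case says that they are equidistributed. In particular, \eqref{eq:manin} implies the Hasse principle and weak approximation.

Two of the earliest pieces of evidence were flag varieties~\cite{FMT89} and complete intersections of large dimension in projective space~\cite{Bir62}. Their simplest combination is a smooth hypersurface in a Grassmannian $\Gr(k,n)$. As far as we know, \eqref{eq:manin} has been open for such hypersurfaces of general degree, however large $n$ is. We prove it for these and for a much wider class of varieties.

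\subsection{From cubes to arbitrary boxes}

Peyre~\cite{Pey01} proposed to treat subvarieties of a given ambient variety by running the circle method on a torsor. Suppose that the ambient variety is the quotient of an open subset of a vector space by a reductive group $G$. Then rational points on the subvariety correspond to orbits of integral solutions of a system of polynomial equations.

The difficulty lies in the shape of a fundamental domain. Unless $G=\Gm$, it consists of boxes whose side lengths $P_1,\dots,P_m$ are unrelated, even on a logarithmic scale. Such boxes come both from the centre of $G$ and from the cusps of its derived group. When Birch's method is applied to them directly, the number of variables that it needs grows with the ratios $\log P_i/\log P_j$. Moreover, the expected formula can fail in such boxes, because of solutions whose short coordinates are special.

Theorem~\ref{thm:boxes} below shows that these special solutions lie on one subvariety of large codimension. Off that subvariety, the expected upper bound holds in all boxes compatible with the equations, and the expected asymptotic formula holds as soon as the shortest side tends to infinity. The equations may have different degrees, and they need not be homogeneous in the individual blocks of variables.

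\subsection{An equidistribution theorem for zero loci in linear quotients}

A \emph{type} consists of the following data:
\begin{enumerate}
\item a split connected reductive group $G$ over $\QQ$ whose derived group is a (possibly empty) product of special linear groups;
\item finitely many irreducible representations $V_\xi$, $\xi\in\Xi$, and a nonzero representation $W$ of $G$.
\end{enumerate}
We require that some central cocharacter $\lambda$ of $G$ has only positive weights on $W$ and on all $V_\xi$.

Given a type, a number field $K$, and multiplicities $n_\xi\ge1$, put $V=\bigoplus_\xi V_\xi^{\oplus n_\xi}$. Let $V^{\mathrm{ss}}$ be the semistable locus for a character $\chi$ of $G$, let $F\colon V_K\to W_K$ be an equivariant polynomial map, and put
\[
Y=V^{\mathrm{ss}}\cap F^{-1}(0).
\]
Suppose that $Y$ is nonempty and that, at every geometric point of $Y$, the stabilizer is trivial and the differential of $F$ is surjective. Then we call $X=Y/G$ a \emph{smooth zero locus} of the given type. For $G=\Gm$ with a single $V_\xi$ of weight one, these are the smooth complete intersections of a given multidegree in projective space.

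\begin{theorem}\label{thm:main}
For every type there is an integer $n_0$ with the following property. Let $X$ be a smooth zero locus of this type over a number field $K$, with $n_\xi\ge n_0$ for all $\xi$. Then $X$ is smooth, projective and geometrically integral, $\omega_X^{-1}$ is big, and $\Pic X_{\overline K}$ is the character group of $G$. There is a dense open subset $U\subset X$ such that \eqref{eq:manin} holds for every adelic metric on $\omega_X^{-1}$ and every continuous function $f$ on $X(\AK)$.

In particular, $X$ satisfies the Manin--Peyre conjecture, the Hasse principle and weak approximation.
\end{theorem}

\begin{remark}
The number $n_0$ is effectively computable and does not depend on $K$, $\chi$ or $F$. We make no attempt to optimize it, and in the special cases that were already known it is far larger than the existing bounds. We do not give an error term.
\end{remark}

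\subsection{Applications to Grassmannians, toric varieties and quivers}

Write $\Sc$ for the tautological subbundle on $\Gr(k,n)$.

\begin{cor}\label{cor:grass}
Fix $k$ and nonempty partitions $\nu_1,\dots,\nu_t$ with at most $k$ parts, and let $\Ec$ be the sum of the Schur powers $S^{\nu_i}\Sc^\vee$. If $n$ is large in terms of these data, then \eqref{eq:manin} holds, with $r=1$, for every zero scheme $X\subset\Gr(k,n)_K$ of a section of $\Ec$ that is smooth of codimension $\rk\Ec$. The same is true for products of $r$ Grassmannians and sums of nontrivial external products of Schur powers.
\end{cor}

This covers smooth complete intersections of any multidegree in ordinary, orthogonal and symplectic Grassmannians. It also covers varieties of subspaces that are isotropic for a given collection of alternating or symmetric tensors, whenever they are smooth of the expected dimension.

\begin{cor}\label{cor:toric}
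Fix a finite set $\Xi\subset\ZZ^r$ and nonzero classes $\delta_1,\dots,\delta_R\in\ZZ^r$. There is an $n_0$ with the following property. Consider a smooth projective split toric variety over $K$ with Picard group $\ZZ^r$, whose invariant prime divisors have classes in $\Xi$, each class in $\Xi$ occurring at least $n_0$ times. Then \eqref{eq:manin} holds for every smooth complete intersection of hypersurfaces of classes $\delta_1,\dots,\delta_R$ in it.
\end{cor}

For instance, this applies to smooth complete intersections with arbitrary, differing multidegrees in any product of large projective spaces.

\begin{cor}\label{cor:quiver}
Fix a vertex set, a dimension vector with greatest common divisor $1$, and an integer $t\ge1$. There is an $n_0$ with the following property. Consider an acyclic quiver on these vertices in which the number of arrows between any two vertices is $0$ or at least $n_0$, together with a stability condition for which semistable representations are stable. Suppose that $t$ relations over $K$, each a linear combination of paths of positive length, cut out a nonempty smooth subscheme $X$ of the expected codimension in the moduli space. Then \eqref{eq:manin} holds for $X$.
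\end{cor}

\begin{remark}
One cannot take $U=X$, even when $r=1$. Let $e\ge k\ge3$. The $k$-planes containing a fixed $(k-1)$-plane form a linear space $\PP^{n-k}\subset\Gr(k,n)$ whose dimension is smaller than its codimension. So a general hypersurface $X$ of degree $e$ through it is smooth. This linear space contains $\gg B^{(n-k+1)/(n-e)}$ points of anticanonical height at most $B$.
\end{remark}

\subsection{Earlier approaches}

For $G=\Gm$, Birch's theorem was extended to differing degrees by Schmidt~\cite{Schm85} and by Browning and Heath-Brown~\cite{BHB17}. It was extended to number fields by Skinner~\cite{Ski97} and by Frei and Madritsch~\cite{FM17}. See \cite{Pey95,Lou15} for the passage to Manin's conjecture, and \cite{BP17,DW26} for reductions in the number of variables.

The closest predecessor of our work is due to Schindler~\cite{Schi16}. She proved Manin's conjecture over $\QQ$ for complete intersections of large dimension in a product of two projective spaces, with all equations of the same bidegree. The idea of freezing the short variables and discarding the special fibres is taken from her paper. There are further results for torus quotients. Mignot~\cite{Mig16} treats hypersurfaces in certain toric varieties, Blomer and Br\"udern~\cite{BB18} treat multihomogeneous diagonal equations, and Pieropan and Schindler~\cite{PS24} treat certain subvarieties of toric varieties. In the nonabelian direction, Brandes~\cite{Bra14,Bra21} counts linear spaces on hypersurfaces by the sizes of their generators.

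In contrast to \cite{Schi16}, we do not sum asymptotic formulas over fibres. Instead we let the frequency in the circle method decide which variables are frozen. This gives a single bound for the exponential sum (Proposition~\ref{prop:pointwise}) that is independent of the shape of the box. We then pass to orbits by integrating over $G(K)\backslash G(\AK)$, in the manner of Siegel and Weil~\cite{Wei82} and of Bhargava's averaging method~\cite{Bha05}.

\subsection{Structure of the article}

Section~\ref{sec:boxes} contains the analytic part of the argument and does not involve $G$. In Section~\ref{sec:quotients} we describe the geometry and the measures of the quotient, and we deduce Theorem~\ref{thm:main} and its corollaries.

\subsection{Notation and conventions}

The field $K$ has degree $d$, ring of integers $\of$, different $\dfr$ and discriminant $\Delta_K$. We write $K_\infty=K\otimes\RR$. For $\beta\in K_\infty$, let $|\beta|$ be the largest modulus of its components, let $\|\beta\|$ be its distance to $\dfr^{-1}$, and let $\psi(\beta)=\exp(2\pi i\Tr\beta)$. The norm of a vector is the largest norm of its entries, and $|\cdot|_{\mathbf A}$ is the idelic norm.

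On $K_v$ we use the Haar measure giving $\of_v$ volume $1$ if $v$ is finite, Lebesgue measure if $v$ is real, and twice Lebesgue measure if $v$ is complex. The resulting measure on $K_\infty$ is self-dual for $\psi$, and $\of$ and $\dfr^{-1}$ have covolumes $|\Delta_K|^{1/2}$ and $|\Delta_K|^{-1/2}$.

The empty set has infinite codimension. We use two standard facts.
\begin{itemize}
\item If irreducible locally closed subvarieties of an affine space have a common point, then the codimension of their intersection is at most the sum of their codimensions. Likewise, a nonempty preimage of such a variety under a linear map has at most the same codimension.
\item A closed subvariety of bounded degree and codimension at least $s$ in an affine space contains a proportion $O(Q^{-ds})$ of the integral points of norm $O(Q)$, for $Q\ge1$. We call this the \emph{trivial bound}.
\end{itemize}

\section{Birch's theorem in arbitrary boxes}\label{sec:boxes}

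Fix positive integers $m$, $R$ and $D$. The letters $c$ and $C$, with or without indices, denote positive constants depending only on these three numbers. Those without indices may change from line to line.

Divide the coordinates of $\Aff^N_K$ into \emph{blocks} $\xb=(\xb_1,\dots,\xb_m)$ of lengths $n_1,\dots,n_m$. We assume throughout that $n=\min n_i$ is large in terms of $m$, $R$ and $D$. Suppose that the blocks are partitioned into \emph{groups}, with the blocks in each group of equal length. Let $Z$ be the locus where the blocks of some group are linearly dependent. Then $\codim Z>n-m$.

Let $F=(F_1,\dots,F_R)$ be polynomials over $\of$ of degree at most $D$. We make two assumptions.
\begin{enumerate}
\item[(A1)] There are positive integers $\lambda_i$ such that each $F_\ell$ is homogeneous of positive degree when the variables in $\xb_i$ have weight $\lambda_i$. We call a set \emph{conical} if it is stable under the corresponding action of $\Gm$.
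\item[(A2)] There is a conical open set $\Omega\supset\Aff^N\setminus Z$ such that the Jacobian matrix of $F$ has rank $R$ everywhere on $Y=\Omega\cap F^{-1}(0)$.
\end{enumerate}
The gauge form $\omega_Y=\mathrm d\xb/\mathrm dF$ defines measures $\mu_v$ on $Y(K_v)$. We put
\[
\mu=|\Delta_K|^{-\dim Y/2}\prod_v\mu_v .
\]

A tuple $P=(P_1,\dots,P_m)$ of real numbers $P_i\ge1$ acts on $K_\infty^N$ by scaling the blocks. It acts on $\AK^N$ through the archimedean component. We call $P$ \emph{admissible} if there are real numbers $M_\ell$ with $F_\ell(P\xb)=M_\ell F_\ell(\xb)$ for all $\ell$, and we then write
\[
\Vc(P)=\prod_{i}P_i^{dn_i}\prod_\ell M_\ell^{-d}.
\]

\begin{theorem}\label{thm:boxes}
The product defining $\mu$ converges absolutely. There is a closed subset $\Sigma\supset Z$ of $\Aff^N_K$ of codimension at least $cn$ with the following property. Let $E\supset\Sigma$ be closed and conical of codimension greater than $R$. Let $\Phi$ be a continuous function of compact support on $Y(\AK)$, extended by zero. Then
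\[
\frac1{\Vc(P)}\sum_{y\in Y(K)\setminus E}\Phi(P^{-1}y)
\]
is bounded as $P$ runs over all admissible tuples, and it tends to $\int\Phi\df\mu$ as $\min P_i\to\infty$.
\end{theorem}

We treat the orderings of the $P_i$ separately, and $\Sigma$ will be the union of the sets obtained for the various orderings. So assume from now on that
\[
P_1\le\dots\le P_m .
\]
Implied constants may depend on $K$, $F$ and the archimedean weight function, but never on $P$.

\subsection{Ranks}

For a multilinear form $T$ in $t$ vector arguments over $\overline K$, put
\[
\gr T=\codim\{(\hb_1,\dots,\hb_{t-1}):T(\hb_1,\dots,\hb_{t-1},\cdot)=0\}.
\]
For $t\ge2$ this is the geometric rank of \cite{KMZ23}. For $t=1$ it is $0$ or $\infty$, according to whether $T$ vanishes or not. Intersecting cones shows that $\gr$ is subadditive. It does not depend on the order of the arguments. Indeed, stratifying by the rank of the bilinear form $T(\hb_1,\dots,\hb_{t-2},\cdot,\cdot)$ shows that the last two arguments can be interchanged.

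Let $f$ be a polynomial in some of the blocks, and let $\eb=(e_i)\ne0$ be a multidegree with $t=\sum e_i$. Write $f_{\eb}$ for the component of $f$ of multidegree $\eb$. Define
\[
T_{f,\eb}(\hb_1,\dots,\hb_t)=\Delta_{\hb_1}\cdots\Delta_{\hb_t}f_{\eb},\qquad \rk f=\max_{\eb\ne0}\gr T_{f,\eb},
\]
where $\Delta_{\hb}$ is the difference operator and exactly $e_i$ of the arguments belong to the $i$th block. We order multidegrees componentwise. These difference operators annihilate every component whose multidegree is not $\ge\eb$. Hence
\begin{equation}\label{eq:difference}
\Delta_{\hb_1}\cdots\Delta_{\hb_t}f=T_{f,\eb}(\hb_1,\dots,\hb_t)\quad\text{if $f$ has no component $>\eb$.}
\end{equation}

\begin{lemma}\label{lem:rank}
Let $f=\sum a_\ell F_\ell$ with $a_\ell\in\overline K$ not all zero. There is a multidegree $\eb\ne0$ such that $f$ has no component $>\eb$ and $\gr T_{f,\eb}\ge c_0n$.
\end{lemma}

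\begin{proof}
Among the $F_\ell$ with $a_\ell\ne0$, keep those of the largest weighted degree, and let $g$ be the corresponding subsum of $f$. If $g_{\eb}\ne0$, then $f_{\eb}=g_{\eb}$ and $f$ has no component $>\eb$. So it suffices to bound $s=\rk g$ from below, and we may assume that $s$ is finite.

Let $e_i\ge1$. Up to a nonzero constant, the gradient of $g_{\eb}$ with respect to $\xb_i$ is the linear form $T_{g,\eb}(\hb_1,\dots,\hb_{t-1},\cdot)$, where the last argument belongs to the $i$th block and each $\hb_k$ is the appropriate block of $\xb$. Its zero set is therefore a nonempty conical closed set of codimension at most $s$. Every component of such a set contains the origin. Intersecting over all $\eb$ and $i$, and then with $F^{-1}(0)$, we find that $\{F=0,\ \nabla g=0\}$ has codimension at most $Cs+R$. By (A2) this set lies in $Z$, so $Cs+R>n-m$.
\end{proof}

\subsection{Special fibres}

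For $0\le j\le m$, let $\Aff_j$ be the affine space of the first $j$ blocks. Let $\Rc_j$ be the set of $\ell$ such that every monomial of $F_\ell$ involves a block of index greater than $j$.

\begin{lemma}\label{lem:special}
There are a number $s\ge cn$ and closed subsets $\Sigma_j\subset\Aff_j$ over $K$ of codimension at least $s$, with $\Sigma_0=\emptyset$ and $\Sigma_m=Z$, such that the following holds for all $j<m$ and $\xb'\in\Aff_j\setminus\Sigma_j$.
\begin{enumerate}
\item The fibre of $\Sigma_{j+1}$ over $\xb'$ has codimension at least $s$.
\item If $f=\sum_{\ell\in\Rc_j}a_\ell F_\ell$ with $a_\ell\in\overline K$ not all zero, then $\rk f(\xb',\cdot)\ge s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $s=cn$ with $c$ small. Fix $j<m$ and $f$ as in (2). The set of $\xb'$ with $\rk f(\xb',\cdot)<s$ is constructible. Suppose that it contains an irreducible locally closed subset $\Gamma$ of codimension $b$.

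Let $\eb=(\eb',\eb'')$ be given by Lemma~\ref{lem:rank}, where $\eb'$ refers to the first $j$ blocks and has sum $t'$. By the definition of $\Rc_j$ we have $\eb''\ne0$. Consider the tuples $(\xb',\hb_1,\dots,\hb_{t'})$, with the $\hb_k$ in the blocks prescribed by $\eb'$, such that all $2^{t'}$ points $\xb'+\sum_{k\in I}\hb_k$ lie in $\Gamma$. Taking all $\hb_k=0$ shows that such tuples exist. So they form a set of codimension at most $2^Db$.

For each of these tuples, \eqref{eq:difference} expresses $T_{f,\eb}(\hb_1,\dots,\hb_{t'},\cdot,\dots,\cdot)$ as a signed sum of $2^{t'}$ forms $T_{f(\zb,\cdot),\eb''}$ with $\zb\in\Gamma$. Its geometric rank is therefore at most $2^Ds$. Counting dimensions fibre by fibre gives
\[
c_0n\le\gr T_{f,\eb}\le2^D(b+s).
\]
Now let the coefficients $a_\ell$ vary in a projective space of dimension less than $R$. We see that the closure $\Gamma_j$ of the set where (2) fails has codimension at least
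\[
2^{-D}c_0n-s-R\ge(m+1)s .
\]

Starting from $\Sigma_m=Z$, let $\Sigma_j$ be the union of $\Gamma_j$ and the closure of the set where (1) fails. Descending induction gives $\codim\Sigma_j\ge(j+1)s$. In particular $\Sigma_0$ is empty. All these sets are Galois invariant.
\end{proof}

We call $\xb$ \emph{good} if $(\xb_1,\dots,\xb_j)\notin\Sigma_j$ for all $j$, and we use the same word for tuples of fewer than $m$ blocks. The points that are not good form a closed set of codimension at least $s$. This is the contribution of the present ordering to $\Sigma$.

Suppose that $\xb'\in\Aff_j$ is good, and consider its integral extensions $\xb$ with $|\xb_i|\ll P_i$. Apply the trivial bound to the first block at which goodness fails. By Lemma~\ref{lem:special}(1),
\begin{equation}\label{eq:extensions}
\text{the extensions that are not good have proportion } O(P_{j+1}^{-ds}).
\end{equation}

\subsection{Differencing along a fibre}

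Fix $w\in C_c^\infty(K_\infty^N)$. Let $\phi$ be a function on $\of^N$ with $|\phi|\le1$ that is periodic modulo some nonzero $q_0\in\of$. The estimates in this subsection and the next are uniform in $\phi$ and $q_0$. For $\bb\in(K_\infty/\dfr^{-1})^R$, put
\[
g_{\bb}(\xb)=\phi(\xb)\,w(P^{-1}\xb)\,\psi\Big(\sum_\ell\beta_\ell F_\ell(\xb)\Big).
\]
The \emph{level} $L(\bb)$ is the least $L\ge1$ for which there is a nonzero $q\in\of$ with
\[
|q|\le L\qquad\text{and}\qquad\|q\beta_\ell\|\le L/M_\ell\quad(1\le\ell\le R).
\]

The next lemma is a form of Weyl's inequality. As in \cite{BP17}, we use short van der Corput differences. We dilate them by powers of $2$, and a comparison of consecutive dilations then replaces Davenport's shrinking lemma.

\begin{lemma}\label{lem:weyl}
There are $c_1\le1$ and $C_1>DR$ such that the following holds for all sufficiently large $Q$. Let $0\le j<m$, and suppose that $P_i\le Q$ for $i\le j$, that $P_{j+1}\ge Q^{C_1}$, and that $|q_0|\le Q$. Let $\xb'\in\Aff_j(\of)\setminus\Sigma_j$, and put $\Pc=\prod_{i>j}P_i^{dn_i}$. If
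\begin{equation}\label{eq:large}
\Big|\sum_{\xb''}g_{\bb}(\xb',\xb'')\Big|\ge Q^{-c_1ds}\,\Pc,
\end{equation}
where $\xb''$ runs over all integral values of the remaining blocks, then $L(\bb)\le Q^{C_1}$.
\end{lemma}

\begin{proof}
Put $c_1=2^{-D-1}(D+1)^{-m}$ and $\eta=2DR+2$. By \eqref{eq:large}, we have $|\xb'|\ll Q$. In this proof, multidegrees refer only to the blocks of index greater than $j$. If a monomial of $F_\ell$ has multidegree $\eb$ in this sense, then admissibility gives
\begin{equation}\label{eq:sizes}
Q^{-D}M_\ell\le P^{\eb}\le M_\ell,\qquad\text{where }P^{\eb}=\prod_{i>j}P_i^{e_i}.
\end{equation}

Say that $\Dc\subset\{1,\dots,R\}$ is \emph{settled at level $L$} if there is a nonzero multiple $q$ of $q_0$ with $|q|\le L$ and $\|q\beta_\ell\|\le L/M_\ell$ for all $\ell\in\Dc$. If $\ell\notin\Rc_j$, then $M_\ell\le Q^D$. So the complement of $\Rc_j$ is settled at level $Q^{D+1}$.

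We shall prove the following claim. Let $\Dc$ be a proper subset that contains the complement of $\Rc_j$ and is settled at level $L$, where $LQ^\eta\le P_{j+1}$. Then a strictly larger set is settled at level
\[
L'=Q^{DR}(2LQ^\eta)^D .
\]
If $C_1$ is large enough, at most $R$ applications of this claim prove the lemma. Let $q$ be as in the definition for $\Dc$ and $L$.

\smallskip
\emph{Step 1: the next equations.} List the $\ell\notin\Dc$ by decreasing $M_\ell$. Cut the list at the first place where the ratio of two consecutive terms exceeds $Q^D$, and let $\Cc$ be the initial part. If there is no such place, let $\Cc$ be the whole list. Then
\begin{equation}\label{eq:cluster}
M_{\ell'}\le Q^{D(R-1)}M_\ell\qquad(\ell\in\Cc,\ \ell'\notin\Dc).
\end{equation}
Let $\Ec$ be the set of multidegrees of the monomials of the $F_\ell$ with $\ell\in\Cc$. It does not contain $0$, because $\Cc\subset\Rc_j$.

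Let $\eb\in\Ec$ and $\ell'\notin\Dc$. By \eqref{eq:sizes}, \eqref{eq:cluster} and $C_1>DR$, no monomial of $F_{\ell'}$ has multidegree $>\eb$. If one of them has multidegree $\eb$, then \eqref{eq:sizes} gives $M_{\ell'}\ge Q^{-D}M_\ell$ for some $\ell\in\Cc$, and so $\ell'\in\Cc$. Write $T_{\ell,\eb}$ for the multilinear form attached to $F_\ell(\xb',\cdot)$ and $\eb$. By \eqref{eq:difference},
\begin{equation}\label{eq:topdifference}
\Delta_{\hb_1}\cdots\Delta_{\hb_t}\sum_{\ell\notin\Dc}\beta_\ell F_\ell(\xb',\cdot)=\sum_{\ell\in\Cc}\beta_\ell T_{\ell,\eb}(\hb_1,\dots,\hb_t).
\end{equation}

\smallskip
\emph{Step 2: differencing.} For $i>j$, let $\bar b_i=\lfloor\log_2(P_i/(LQ^\eta))\rfloor\ge0$, and put $\bar b=\min_{\eb\in\Ec}\sum_ie_i\bar b_i$. By \eqref{eq:sizes} and \eqref{eq:cluster},
\begin{equation}\label{eq:bbar}
2^{-\bar b}\le L'/M_\ell\qquad(\ell\in\Cc).
\end{equation}
Fix an integer $0\le b\le\bar b$ and a multidegree $\eb\in\Ec$. Let $i(1),\dots,i(t)$ be the blocks to which the arguments of $T_{\ell,\eb}$ belong. Choose integers $0\le b_k\le\bar b_{i(k)}$ with sum $b$.

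Let $g=g_{\bb}(\xb',\cdot)$. Average the translates of $g$ by the vectors $2^{b_1}\hb_1$, with $\hb_1$ integral in block $i(1)$ and $|\hb_1|\le Q/2$. These translates are supported on a common set of $O(\Pc)$ lattice points. So the Cauchy--Schwarz inequality gives
\[
\Big|\frac1\Pc\sum_{\xb''}g(\xb'')\Big|^2\ll\mathop{\mathbb E}_{|\hb_1|\le Q}\Big|\frac1\Pc\sum_{\xb''}g(\xb''+2^{b_1}\hb_1)\overline{g(\xb'')}\Big|,
\]
where $\mathbb E$ denotes an average over integral vectors. After $t-1$ such steps, we have
\begin{equation}\label{eq:vdc}
\Big|\frac1\Pc\sum_{\xb''}g(\xb'')\Big|^{2^{t-1}}\ll\mathop{\mathbb E}_{|\underline{\hb}|\le Q}\Big|\frac1\Pc\sum_{\xb''}g_{\underline{\hb}}(\xb'')\Big|.
\end{equation}
Here $\underline{\hb}=(\hb_1,\dots,\hb_{t-1})$, and $g_{\underline{\hb}}$ is the iterated multiplicative difference of $g$ along the vectors $2^{b_k}\hb_k$.

Let $\ub$ be a standard basis vector of block $i(t)$, and let $\omega$ belong to a fixed integral basis of $\of$. Put $\vb=2^{b_t}q\omega\ub$. We examine the factors of $g_{\underline{\hb}}$ along a progression $\xb''+y\vb$ with $y\in\ZZ$.
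\begin{itemize}
\item The factors coming from $\phi$ are constant.
\item The factors coming from $w$ are smooth in $y$, and their $k$th derivatives are $O_k(Q^{-\eta k})$.
\item For $\ell\in\Dc$, write $q\beta_\ell\equiv\theta_\ell \pmod{\dfr^{-1}}$ with $|\theta_\ell|\le L/M_\ell$. For an integral point $\zb$ we have
\[
\psi(\beta_\ell F_\ell(\zb+y\vb))=\psi(\beta_\ell F_\ell(\zb))\,\psi\Big(\theta_\ell\,\frac{F_\ell(\zb+y\vb)-F_\ell(\zb)}q\Big).
\]
On the support of the weight, the $k$th derivative of the last phase, for $k\ge1$, is
\[
\ll|\theta_\ell|\,|q|^{k-1}(2^{b_t}/P_{i(t)})^kM_\ell\le Q^{-\eta k}.
\]
\item By \eqref{eq:topdifference}, the remaining factors combine to a constant times $\exp(2\pi i\vartheta y)$, where
\[
\vartheta=\Tr\Big(\omega\,2^bq\sum_{\ell\in\Cc}\beta_\ell T_{\ell,\eb}(\underline{\hb},\ub)\Big).
\]
\end{itemize}
Suppose that $\vartheta$ has distance at least $Q^{1-\eta}$ from $\ZZ$ for some $\ub$ and $\omega$. Summing by parts $k$ times on every progression then gives $\sum_{\xb''}g_{\underline{\hb}}(\xb'')\ll_kQ^{-k}\Pc$. We take $k$ large and compare \eqref{eq:large} with \eqref{eq:vdc}. This yields a set $\Hc_{\eb}$ of tuples $\underline{\hb}$, of density $\gg Q^{-2^Dc_1ds}$ among those with $|\underline{\hb}|\le Q$, such that
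\begin{equation}\label{eq:small}
\Big\|2^bq\sum_{\ell\in\Cc}\beta_\ell T_{\ell,\eb}(\underline{\hb},\ub)\Big\|\ll Q^{1-\eta}\qquad\text{for all $\underline{\hb}\in\Hc_{\eb}$ and all $\ub$.}
\end{equation}
For $t=1$, this means that \eqref{eq:small} holds for the empty tuple.

\smallskip
\emph{Step 3: separating the frequencies.} Keep $b$ fixed. Given one tuple $\underline{\hb}_{\eb}$ for each $\eb\in\Ec$, form the matrix with entries $T_{\ell,\eb}(\underline{\hb}_{\eb},\ub)$. Its rows are indexed by $\ell\in\Cc$ and its columns by the pairs $(\eb,\ub)$.

By Lemma~\ref{lem:special}(2), any given nontrivial linear relation between the rows holds only in codimension at least $s$. So the rows are dependent only on a variety of codimension at least $s-R>s/2$. Its degree is bounded independently of $\xb'$. On the other hand, $\prod_{\eb}\Hc_{\eb}$ has density $\gg Q^{-ds/2}$, since $|\Ec|\le(D+1)^m$. By the trivial bound, it contains a point at which the rows are independent.

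At this point the entries lie in $\of$ and are $O(Q^D)$. Let $\rho_b$ be a nonzero maximal minor. Cramer's rule and \eqref{eq:small} give
\begin{equation}\label{eq:cramer}
|\rho_b|\ll Q^{DR},\qquad\|\rho_b2^bq\beta_\ell\|\ll Q^{DR+1-\eta}\quad(\ell\in\Cc).
\end{equation}

\smallskip
\emph{Step 4: comparing the scales.} Fix $\ell\in\Cc$. For $0\le b\le\bar b$, write $\rho_b2^bq\beta_\ell=a_b+\epsilon_b$, with $a_b\in\dfr^{-1}$ and $\epsilon_b$ bounded as in \eqref{eq:cramer}. For $b<\bar b$,
\[
\rho_ba_{b+1}-2\rho_{b+1}a_b=2\rho_{b+1}\epsilon_b-\rho_b\epsilon_{b+1}=O(Q^{-1}).
\]
The left-hand side lies in the lattice $\dfr^{-1}$, so it vanishes. Hence $a_b/(2^b\rho_b)$ is independent of $b$, and
\[
|\rho_0\rho_{\bar b}q\beta_\ell-\rho_{\bar b}a_0|=2^{-\bar b}|\rho_0\epsilon_{\bar b}|\le2^{-\bar b}.
\]
We also have $|\rho_0\rho_{\bar b}|\le Q^\eta$. By \eqref{eq:bbar}, the element $\rho_0\rho_{\bar b}q$ shows that $\Dc\cup\Cc$ is settled at level $L'$.
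\end{proof}

\subsection{Minor arcs and a sieve}

Put
\[
S_\phi(\bb)=\sum_{\xb\in\of^N\text{ good}}g_{\bb}(\xb).
\]

\begin{prop}\label{prop:pointwise}
There is a $C_2\ge1$ such that, for every admissible $P$ and every $\bb$ with $L(\bb)\ge|q_0|^{C_2}$,
\[
S_\phi(\bb)\ll L(\bb)^{-cdn}\prod_iP_i^{dn_i}.
\]
\end{prop}

\begin{proof}
Let $C_2=(2C_1)^{m+1}$. We may assume that $L=L(\bb)$ is large. As $Q$ runs over the numbers $L^{(2C_1)^{-k}}$ with $1\le k\le m+1$, the intervals $(Q,Q^{C_1})$ are disjoint. Choose $Q$ so that this interval contains none of the $P_i$. Then
\[
|q_0|\le L^{1/C_2}\le Q\qquad\text{and}\qquad Q^{C_1}\le L^{1/2}.
\]
Let $j$ be the number of $i$ with $P_i\le Q$. If $j=m$, then all $M_\ell$ are at most $Q^D$. This gives $L\ll Q^D\le L^{1/2}$, which is impossible. So $j<m$.

For each good $\xb'\in\Aff_j(\of)$, Lemma~\ref{lem:weyl} bounds the sum over all extensions of $\xb'$ by $Q^{-c_1ds}\Pc$. By \eqref{eq:extensions}, removing the extensions that are not good changes this sum by $O(Q^{-ds}\Pc)$. Summing over $\xb'$ proves the proposition.
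\end{proof}

Multiplication by a nonzero $q\in\of$ preserves the Haar measure of $K_\infty/\dfr^{-1}$. Therefore
\begin{equation}\label{eq:measure}
\operatorname{meas}\{\bb:L(\bb)\le L\}\ll L^{d(R+1)}\prod_\ell M_\ell^{-d}.
\end{equation}
Since $n$ is large, dyadic summation in Proposition~\ref{prop:pointwise} gives
\begin{equation}\label{eq:tail}
\int_{L(\bb)>L}|S_\phi(\bb)|\df\bb\ll L^{-2d}\,\Vc(P)\qquad(L\ge|q_0|^{C_2}).
\end{equation}
Estimating the remaining part trivially, we obtain
\begin{equation}\label{eq:L1}
\int|S_\phi(\bb)|\df\bb\ll_{q_0}\Vc(P).
\end{equation}

The next lemma plays the role of Ekedahl's sieve~\cite{Eke91}. For a prime $\pf$, let $\zeta_\pf$ be the indicator function of the set of $\xb$ for which the blocks of some group are linearly dependent modulo $\pf$.

\begin{lemma}\label{lem:sieve}
Uniformly in $\pf$ and $P$, we have $\int|S_{\zeta_\pf}(\bb)|\df\bb\ll\Np^{-2}\,\Vc(P)$.
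\end{lemma}

\begin{proof}
Let $\xb$ be a good point in the support of the sum. Choose a group that is dependent modulo $\pf$. Let $\xb_i$ be its first block that depends modulo $\pf$ on the earlier blocks of the group. Since $\xb\notin Z$, these earlier blocks and $\xb_i$ have a nonzero maximal minor. This minor lies in $\pf$ and is $O(P_i^m)$. Thus $P_i^d\gg\Np^{1/m}$.

Given the other blocks, $\xb_i$ lies modulo $\pf$ in a subspace of dimension less than $m$. A residue class modulo $\pf$ contains a proportion $O(\Np^{-1}+P_i^{-d})$ of the integers of size $O(P_i)$. Hence
\[
S_{\zeta_\pf}(\bb)\ll\Np^{-(n-m)/m}\prod_iP_i^{dn_i}.
\]
By Minkowski's theorem, we may take $q_0\in\pf$ with $|q_0|^d\asymp\Np$. Now \eqref{eq:measure} and \eqref{eq:tail}, with $L=|q_0|^{C_2}$, bound the integral by a constant times
\[
\big(\Np^{C_2(R+1)-(n-m)/m}+\Np^{-2}\big)\Vc(P).
\]
This suffices, as $n$ is large.
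\end{proof}

\subsection{Major arcs}

For $\gb\in(K/\dfr^{-1})^R$, let $\Sf_\phi(\gb)$ be the mean value of the periodic function $\phi(\xb)\psi(\gb\cdot F(\xb))$ on $\of^N$. For $\tb\in K_\infty^R$, let
\[
\If_w(\tb)=\int_{K_\infty^N}w(\xb)\psi(\tb\cdot F(\xb))\df\xb .
\]
By orthogonality,
\[
N_\phi(P):=\sum_{\substack{\xb\in\of^N\text{ good}\\F(\xb)=0}}\phi(\xb)w(P^{-1}\xb)=|\Delta_K|^{R/2}\int S_\phi(\bb)\df\bb .
\]

\begin{lemma}\label{lem:major}
Fix $\phi$ and $w$. Then $\Sf_\phi$ is summable, $\If_w$ is integrable, and
\[
\frac{N_\phi(P)}{\Vc(P)}\longrightarrow|\Delta_K|^{-(N-R)/2}\sum_{\gb}\Sf_\phi(\gb)\int\If_w(\tb)\df\tb\qquad(P_1\to\infty).
\]
Moreover, $\sum_{\gb}|\Sf_{\zeta_\pf}(\gb)|\ll\Np^{-2}$.
\end{lemma}

\begin{proof}
Consider the points with $\beta_\ell=\gamma_\ell+\theta_\ell/M_\ell$, where $\gb$ lies in a fixed finite set and $\tb$ in a fixed ball. Since $M_\ell\ge P_1$, these arcs are disjoint for large $P_1$. Riemann summation and \eqref{eq:extensions} with $j=0$ show that, uniformly on the arcs,
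\[
S_\phi(\bb)\prod_iP_i^{-dn_i}\longrightarrow|\Delta_K|^{-N/2}\Sf_\phi(\gb)\If_w(\tb).
\]

Integrate the absolute value over the arcs, and let $P_i=t^{\lambda_i}$ with $t\to\infty$, using the good set for the corresponding ordering. By \eqref{eq:L1}, the product $\sum|\Sf_\phi|\int|\If_w|$ is finite. By Lemma~\ref{lem:sieve}, it is $O(\Np^{-2})$ for $\phi=\zeta_\pf$. Taking $\phi=1$, or taking $w$ with nonzero integral, gives the assertions about the two factors.

For any $L$, the arcs contain $\{L(\bb)\le L\}$ once the finite set and the ball are large enough in terms of $L$. The limit formula now follows from \eqref{eq:tail}.
\end{proof}

\subsection{Proof of the counting theorem}

\begin{proof}[Proof of Theorem~\ref{thm:boxes}]
Let $\phi_\pf$ be a locally constant function on $\of_\pf^N$. Summing $\Sf_{\phi_\pf}(\gb)$ over those $\gb$ that are killed by a power of $\pf$ gives the local density
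\[
\sigma_\pf(\phi_\pf)=\lim_{k\to\infty}\Np^{kR}\int_{F(\xb)\equiv0\bmod\pf^k}\phi_\pf(\xb)\df\xb .
\]
If $\phi_\pf$ is supported in $\Omega(K_\pf)$, then $\sigma_\pf(\phi_\pf)=\int\phi_\pf\df\mu_\pf$ by (A2). Similarly, if $w$ is supported in $\Omega(K_\infty)$, then Fourier inversion gives $\int\If_w(\tb)\df\tb=\int w\df\mu_\infty$, where $\mu_\infty=\prod_{v\mid\infty}\mu_v$.

Fix an integral model of $\Omega$, and let $\phi_\pf^\circ$ be the indicator function of its $\of_\pf$-points. For almost all $\pf$ we have $0\le1-\phi^\circ_\pf\le\zeta_\pf$ on $\of_\pf^N$. Hence
\[
|\sigma_\pf(\phi_\pf^\circ)-1|\le|\sigma_\pf(1)-1|+\sigma_\pf(\zeta_\pf).
\]
Both terms are summable over $\pf$ by Lemma~\ref{lem:major}. So the product defining $\mu$ converges absolutely.

Since $Y$ and $E$ are conical, we may rescale $\Phi$ by an element of $\Gm(\QQ)$ so that its support is integral at all finite places. This preserves $\mu$, by the product formula. Points outside $E$ are good. So the boundedness assertion follows from \eqref{eq:L1}, with $\phi=1$ and a weight $w$ that majorizes $|\Phi|$.

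We next prove the limit formula for the sum over all good points. By uniform approximation and the bound just obtained, we may assume that $\Phi$ is the restriction of $w\prod_\pf\phi_\pf$. Here $w\ge0$ and $0\le\phi_\pf\le1$ are supported in $\Omega$, and $\phi_\pf=\phi_\pf^\circ$ for almost all $\pf$. For large $T$, let $\phi=\prod_{\Np\le T}\phi_\pf$. By Lemma~\ref{lem:sieve},
\[
0\le N_\phi(P)-\sum_{y\in Y(K)\text{ good}}\Phi(P^{-1}y)\le\sum_{\Np>T}N_{\zeta_\pf}(P)\ll T^{-1}\Vc(P).
\]
By Lemma~\ref{lem:major} and the Chinese remainder theorem, $N_\phi(P)/\Vc(P)$ tends to
\[
|\Delta_K|^{-\dim Y/2}\int w\df\mu_\infty\prod_{\Np\le T}\int\phi_\pf\df\mu_\pf\prod_{\Np>T}\sigma_\pf(1).
\]
Letting $T\to\infty$ gives the limit $\int\Phi\df\mu$.

It remains to remove the good points that lie on $E$. Fix a prime $\pf$. The adelic points whose $\pf$-component lies in $E$ form a closed $\mu$-null set, because $\dim E<\dim Y$. Let $\Phi'\ge0$ be a test function that majorizes $|\Phi|$ on this set and has arbitrarily small integral. The limit formula for $\Phi'$ shows that the points on $E$ contribute $o(\Vc(P))$.
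\end{proof}

\section{Equidistribution on zero loci in linear quotients}\label{sec:quotients}

Let $X=Y/G$ be a smooth zero locus of a given type, with $n=\min n_\xi$ large in terms of the type. Let $\widehat G$ be the character group of $G$, written additively, and let $r$ be its rank. Put
\[
\delta_\xi=\det V_\xi\in\widehat G,\qquad\kappa=\sum_\xi n_\xi\delta_\xi-\det W .
\]

Fix a split maximal torus of $G$ and weight bases of $W$ and of the $V_\xi$. Then $V_\xi^{\oplus n_\xi}$ is a space of matrices with $\dim V_\xi$ rows and $n_\xi$ columns. We take the rows as blocks, and the rows of each matrix as a group. After scaling, the components $F_\ell$ of $F$ have integral coefficients. The numbers $m=\sum\dim V_\xi$ and $R=\dim W$ depend only on the type. So does $D$, for which we may take the largest weight of $\lambda$ on $W$. The cocharacter $\lambda$ gives (A1). Part (1) of the next lemma gives (A2) with $\Omega=V^{\mathrm{ss}}$.

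\subsection{The geometry of the quotient}

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item We have $V\setminus Z\subset V^{\mathrm{ss}}$.
\item The variety $X$ is smooth, projective and geometrically integral. The map $\pi\colon Y\to X$ is a Zariski locally trivial $G$-torsor.
\item We have $\Pic X_{\overline K}=\widehat G$, and the effective cone is generated by the $\delta_\xi$. Its interior contains $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Hilbert--Mumford criterion~\cite[Prop.~2.5]{Kin94}, a point $y$ is semistable if and only if $\langle\chi,\nu\rangle\ge0$ for every cocharacter $\nu$ such that $\lim_{t\to0}\nu(t)y$ exists. If $y\notin Z$, then the columns of its matrices span every $V_\xi$. So the existence of the limit for $y$ forces $\nu$ to have nonnegative weights on all of $V$. The limit then exists for a semistable point as well, and hence $\langle\chi,\nu\rangle\ge0$.

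(2) Let $\overline Y=F^{-1}(0)$ over $\overline K$. Its components have codimension at most $R$, and $\codim Z\ge R+4$. So $\overline Y$ is a complete intersection that is smooth outside codimension $4$. It is thus normal. It is also connected, because it is conical, and so it is integral.

All orbits in $Y$ have the same dimension and are therefore closed in $Y$. Hence $X$ is the GIT quotient of $F^{-1}(0)$, and $\pi$ is a torsor by Luna's slice theorem. It follows that $X$ is smooth. It is projective because $\lambda$ leaves no nonconstant polynomial invariant. Torsors under $\Gm$ and $\SL_k$ are Zariski locally trivial, and so the same holds for $G$.

(3) A local complete intersection that is regular in codimension $3$ is locally factorial~\cite[Exp.~XI, Cor.~3.14]{SGA2}. A positively graded normal domain over a field has the same class group as its localization at the vertex~\cite[Cor.~10.3]{Fos73}. So the coordinate ring of $\overline Y$ is factorial, and its units are constant. Since $\overline Y\setminus Y$ has codimension at least $2$, the variety $Y_{\overline K}$ has trivial Picard group and only constant units. Descent along $\pi$ gives $\Pic X_{\overline K}=\widehat G$. The sections of the line bundle of $\delta\in\widehat G$ are the regular functions on $\overline Y$ that transform by $\delta$.

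Restriction to the connected centre of $G$ is injective on $\widehat G$. It sends $\delta_\xi$ to a positive multiple of the central character of $V_\xi$. So every effective class lies in the cone generated by the $\delta_\xi$. Conversely, the maximal minors of the $\xi$th matrix transform by $\delta_\xi$, and they do not all vanish on $Y$. The $\delta_\xi$ span $\widehat G_\RR$, because the centre acts faithfully. Hence $\kappa$ is an interior point of the cone for large $n$.
\end{proof}

\subsection{Heights and measures}

Dividing $\omega_Y$ by an invariant gauge form $\omega_G$ on $G$ gives a nowhere vanishing section $\varpi$ of $\pi^*\omega_X$. It satisfies $\varpi(gy)=\kappa(g)\varpi(y)$. So the anticanonical class is $\kappa$, and it is big by Lemma~\ref{lem:geometry}.

Fix an adelic metric on $\omega_X^{-1}$, and give $\omega_X$ the dual metric. The function
\[
h(y)=\prod_v\|\varpi(y_v)\|_v
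\]
is continuous on $Y(\AK)$ and satisfies
\begin{equation}\label{eq:height}
h(gy)=|\kappa(g)|_{\mathbf A}\,h(y),\qquad h(y)=H(\pi(y))\quad\text{for }y\in Y(K).
\end{equation}

Let $\rho_K$ be the residue of the Dedekind zeta function at $1$. Put $\epsilon_v=(1-\Np^{-1})^r$ at a finite place $v=\pf$, and $\epsilon_v=1$ otherwise. The Tamagawa measures of $X$ and $G$ are
\[
\tau_H=\frac{\rho_K^r}{|\Delta_K|^{\dim X/2}}\prod_v\epsilon_v\tau_v,\qquad \mathrm dg=\frac{\rho_K^{-r}}{|\Delta_K|^{\dim G/2}}\prod_v\epsilon_v^{-1}|\omega_G|_v,
\]
where $\tau_v=|\omega|_v/\|\omega\|_v$ for any local gauge form $\omega$ on $X$. In a local trivialization of $\pi$, the measure $\mu_v$ is the product of $|\omega_G|_v$ and $\tau_v$ with the density $\|\varpi\|_v$. The products defining $\mu$ and $\mathrm dg$ converge absolutely, and hence so does the one defining $\tau_H$. We obtain
\begin{equation}\label{eq:fubini}
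\int_{Y(\AK)}\Phi\df\mu=\int_{X(\AK)}\int_{G(\AK)}(h\Phi)(gy_x)\df g\df\tau_H(x),
\end{equation}
where $y_x$ is any point above $x$. This is the usual comparison of measures on a torsor; compare \cite{Sal98}.

The map $g\mapsto(\delta\mapsto\log|\delta(g)|_{\mathbf A})$ sends $G(\AK)$ onto $\mathfrak a=\Hom(\widehat G,\RR)$. Call its kernel $G(\AK)^1$. The map has a section $u\mapsto z_u$ with values in the connected component of the real points of the centre, embedded diagonally in $G(K_\infty)$. Normalize Lebesgue measure on $\mathfrak a$ by the lattice $\Hom(\widehat G,\ZZ)$. For the resulting measure on $G(\AK)^1$,
\begin{equation}\label{eq:tamagawa}
\operatorname{vol}\big(G(K)\backslash G(\AK)^1\big)=1.
\end{equation}
Indeed, this volume is the Tamagawa number of $G$. That number is $1$ for $\Gm$ and $\SL_k$~\cite{Wei82}, and hence also for an extension of a split torus by a product of special linear groups~\cite[\S10]{San81}.

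The dual of the effective cone is $\Lambda=\{u\in\mathfrak a:\langle\delta_\xi,u\rangle\ge0\text{ for all }\xi\}$, and $\lambda$ defines an interior point of it. By definition,
\[
\alpha(X)=\frac1{(r-1)!}\int_\Lambda e^{-\langle\kappa,u\rangle}\df u .
\]
So the part of $\Lambda$ where $\langle\kappa,u\rangle\le T$ has volume $\alpha(X)T^r/r$. For every fixed $t\in\RR$, it follows that
\begin{equation}\label{eq:cone}
\int_{\substack{u\in\Lambda+t\lambda\\ \langle\kappa,u\rangle\le\log B}}e^{\langle\kappa,u\rangle}\df u\sim\alpha(X)B(\log B)^{r-1}.
\end{equation}

\subsection{Reduction theory}

Let $\Sigma$ be as in Theorem~\ref{thm:boxes}, and let $E$ be the closure of $G\cdot\Sigma$. Then $E$ is conical, and its codimension is at least $cn-\dim G>R$. So
\[
U=(Y\setminus E)/G
\]
is a dense open subset of $X$. For a continuous function $\Phi\ge0$ of compact support on $Y(\AK)$, define a function on $G(K)\backslash G(\AK)$ by
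\[
\Theta(g)=\sum_{y\in Y(K)\setminus E}\Phi(g^{-1}y).
\]

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item We have $\Theta(g)\ll|\kappa(g)|_{\mathbf A}$ for all $g\in G(\AK)$.
\item There is a $t_0$ such that $\Theta(z_ug)=0$ for all $g\in G(\AK)^1$ and $u\notin\Lambda-t_0\lambda$.
\item For fixed $g\in G(\AK)^1$, we have $e^{-\langle\kappa,u\rangle}\Theta(z_ug)\to\int\Phi\df\mu$ as $\min_\xi\langle\delta_\xi,u\rangle\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A\subset G(K_\infty)$ be the connected component of the real points of the maximal torus, embedded diagonally. An element $a\in A$ scales the $i$th block by a positive real number $P_i$. It also scales each $F_\ell$, by equivariance. If all $P_i\ge1$, then $P$ is admissible and $\Vc(P)=|\kappa(a)|_{\mathbf A}$.

(1) By reduction theory~\cite{Bor63}, there is a compact set $\mathcal K$ with $G(\AK)=G(K)A\mathcal K$. One test function majorizes all translates of $\Phi$ by $\mathcal K$. Replacing $\Phi$ by it, we may assume that $g=a\in A$.

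Suppose that $y$ contributes to $\Theta(a)$. Then $y$ lies in a fixed lattice, and its $i$th block is $O(P_i)$. All its blocks are nonzero, since $y\notin Z$. Hence $P_i\gg1$ for all $i$. After multiplying $a$ by a fixed element of $\lambda(\RR_{>0})$ and translating $\Phi$ accordingly, we have $P_i\ge1$. Now Theorem~\ref{thm:boxes} gives the bound.

(2) Suppose that $y$ contributes to $\Theta(z_ug)$, and let $\Delta$ be a maximal minor of the $\xi$th matrix with $\Delta(y)\ne0$. By the product formula,
\[
1=|\Delta(y)|_{\mathbf A}=e^{\langle\delta_\xi,u\rangle}\,|\Delta((z_ug)^{-1}y)|_{\mathbf A}\ll e^{\langle\delta_\xi,u\rangle}.
\]

(3) Apply Theorem~\ref{thm:boxes} to $a=z_u$ and the function $y\mapsto\Phi(g^{-1}y)$. This function has the same integral as $\Phi$, because $|\kappa(g)|_{\mathbf A}=1$.
\end{proof}

\begin{prop}\label{prop:integral}
As $B\to\infty$,
\[
I(B):=\int_{\substack{G(K)\backslash G(\AK)\\|\kappa(g)|_{\mathbf A}\le B}}\Theta(g)\df g=\Big(\alpha(X)\int\Phi\df\mu+o(1)\Big)B(\log B)^{r-1}.
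\]
\end{prop}

\begin{proof}
For $g\in G(\AK)^1$ and $B\ge2$, put
\[
J_B(g)=\frac1{B(\log B)^{r-1}}\int_{\langle\kappa,u\rangle\le\log B}\Theta(z_ug)\df u .
\]
By \eqref{eq:cone} and Lemma~\ref{lem:theta}(1) and (2), this is bounded uniformly in $g$ and $B$. For each fixed $t>0$, the same facts show that the points $u\notin\Lambda+t\lambda$ contribute $o(1)$ to it. Lemma~\ref{lem:theta}(3) then gives $J_B(g)\to\alpha(X)\int\Phi\df\mu$ for each $g$. The proposition follows from dominated convergence and \eqref{eq:tamagawa}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The geometric assertions have been proved above. For \eqref{eq:manin}, we may assume that $X(\AK)\ne\emptyset$ and $f\ge0$. Write $N_f(B)$ for its left-hand side.

Let $\varepsilon>0$. By local triviality, the map $Y(\AK)\to X(\AK)$ is open and surjective, and its fibres are the $G(\AK)$-orbits. By \eqref{eq:height}, it remains surjective on the open set $\{1<h<1+\varepsilon\}$. Since $X(\AK)$ is compact, there is a continuous $\Phi_0\ge0$ with compact support in this set whose integral over every fibre is positive. Multiplying $\Phi_0$ by a continuous function on $X(\AK)$, we obtain $\Phi$ with
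\[
\int_{G(\AK)}\Phi(g^{-1}y)\df g=f(\pi(y))\qquad\text{for all }y\in Y(\AK).
\]
By \eqref{eq:fubini},
\[
\int f\df\tau_H\le\int\Phi\df\mu\le(1+\varepsilon)\int f\df\tau_H .
\]

Above each $x\in U(K)$ lies exactly one $G(K)$-orbit in $Y(K)\setminus E$, and it is free. Choose a point $y_x$ in it. Unfolding gives
\[
I(B)=\sum_{x\in U(K)}\int_{\substack{G(\AK)\\|\kappa(g)|_{\mathbf A}\le B}}\Phi(g^{-1}y_x)\df g .
\]
By \eqref{eq:height}, the integrand vanishes unless $1<H(x)/|\kappa(g)|_{\mathbf A}<1+\varepsilon$. So the term of $x$ equals $f(x)$ if $H(x)\le B$, vanishes if $H(x)>(1+\varepsilon)B$, and always lies between $0$ and $f(x)$. Thus
\[
I\big(B/(1+\varepsilon)\big)\le N_f(B)\le I(B).
\]
We apply Proposition~\ref{prop:integral} and let $\varepsilon\to0$. This proves \eqref{eq:manin}. Since $\tau_H$ has full support, $U(K)$ is dense in $X(\AK)$.
\end{proof}

\subsection{Corollaries}

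In each case, the assumption that $X$ is smooth of the expected codimension means that the differential of $F$ is surjective along $Y$.

\begin{proof}[Proof of Corollary~\ref{cor:grass}]
Take $G=\GL_k$, its standard representation with multiplicity $n$, and $\chi=\det$. Then $V^{\mathrm{ss}}$ consists of the $k\times n$ matrices of rank $k$, and $V^{\mathrm{ss}}/G=\Gr(k,n)$. Let $W$ be the sum of the Schur modules for the $\nu_i$. A section of $\Ec$ is an equivariant map $V^{\mathrm{ss}}\to W$, and it extends to $V$ by normality. The scalar matrices give $\lambda$. For a product of Grassmannians, take the product of these data.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
Use the Cox presentation of the toric variety, with $G=\Gm^r$ and an ample class $\chi$. The effective cone is strictly convex, so some cocharacter is positive on all nonzero effective classes. Take for $W$ the sum of the characters $\delta_1,\dots,\delta_R$.
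\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quiver}]
Let $(k_i)$ be the dimension vector, and put $G=(\prod_i\GL_{k_i})/\Gm$. As $\gcd(k_i)=1$, its derived group is $\prod_i\SL_{k_i}$. Stable representations have trivial stabilizer in $G$. Take for the $V_\xi$ the representations $\Hom(K^{k_i},K^{k_j})$ for the pairs $(i,j)$ joined by arrows, and let $W$ have one summand of this form for each relation. An ordering of the vertices compatible with the arrows gives $\lambda$. Only finitely many types arise in this way.
\end{proof}

\begin{thebibliography}{KMZ23}

\bibitem[BB18]{BB18} V.~Blomer and J.~Br\"udern, \emph{Counting in hyperbolic spikes: the Diophantine analysis of multihomogeneous diagonal equations}, J. Reine Angew. Math. \textbf{737} (2018), 255--300.

\bibitem[Bha05]{Bha05} M.~Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. (2) \textbf{162} (2005), 1031--1063.

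\bibitem[BHB17]{BHB17} T.~D. Browning and D.~R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. \textbf{19} (2017), 357--394.

\bibitem[Bir62]{Bir62} B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem[Bor63]{Bor63} A.~Borel, \emph{Some finiteness properties of adele groups over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{16} (1963), 5--30.

\bibitem[BP17]{BP17} T.~D. Browning and S.~M. Prendiville, \emph{Improvements in Birch's theorem on forms in many variables}, J. Reine Angew. Math. \textbf{731} (2017), 203--234.

\bibitem[Bra14]{Bra14} J.~Brandes, \emph{Forms representing forms and linear spaces on hypersurfaces}, Proc. Lond. Math. Soc. (3) \textbf{108} (2014), 809--835.

\bibitem[Bra21]{Bra21} J.~Brandes, \emph{The density of rational lines on hypersurfaces: a bihomogeneous perspective}, Monatsh. Math. \textbf{195} (2021), 191--231.

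\bibitem[DW26]{DW26} Y.~Diao and L.~Wurzinger, \emph{Forms and polynomial covers in many variables}, arXiv:2611.33114.

\bibitem[Eke91]{Eke91} T.~Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem[FM17]{FM17} C.~Frei and M.~Madritsch, \emph{Forms of differing degrees over number fields}, Mathematika \textbf{63} (2017), 92--123.

\bibitem[FMT89]{FMT89} J.~Franke, Yu.~I. Manin, and Yu.~Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989), 421--435.

\bibitem[Fos73]{Fos73} R.~M. Fossum, \emph{The divisor class group of a Krull domain}, Springer, 1973.

\bibitem[Kin94]{Kin94} A.~D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford Ser. (2) \textbf{45} (1994), 515--530.

\bibitem[KMZ23]{KMZ23} S.~Kopparty, G.~Moshkovitz, and J.~Zuiddam, \emph{Geometric rank of tensors and subrank of matrix multiplication}, Discrete Anal. (2023), Paper No.~1.

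\bibitem[Lou15]{Lou15} D.~Loughran, \emph{Rational points of bounded height and the Weil restriction}, Israel J. Math. \textbf{210} (2015), 47--79.

\bibitem[Mig16]{Mig16} T.~Mignot, \emph{Points de hauteur born\'ee sur les hypersurfaces lisses des vari\'et\'es toriques}, Acta Arith. \textbf{172} (2016), 1--97.

\bibitem[Pey95]{Pey95} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem[Pey01]{Pey01} E.~Peyre, \emph{Torseurs universels et m\'ethode du cercle}, in: Rational points on algebraic varieties, Progr. Math. 199, Birkh\"auser, 2001, 221--274.

\bibitem[Pey03]{Pey03} E.~Peyre, \emph{Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux \textbf{15} (2003), 319--349.

\bibitem[PS24]{PS24} M.~Pieropan and D.~Schindler, \emph{Points of bounded height on certain subvarieties of toric varieties}, preprint, 2024.

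\bibitem[Sal98]{Sal98} P.~Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque \textbf{251} (1998), 91--258.

\bibitem[San81]{San81} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. \textbf{327} (1981), 12--80.

\bibitem[Schi16]{Schi16} D.~Schindler, \emph{Manin's conjecture for certain biprojective hypersurfaces}, J. Reine Angew. Math. \textbf{714} (2016), 209--250.

\bibitem[Schm85]{Schm85} W.~M. Schmidt, \emph{The density of integer points on homogeneous varieties}, Acta Math. \textbf{154} (1985), 243--296.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Ski97]{Ski97} C.~M. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. \textbf{106} (1997), 11--29.

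\bibitem[Wei82]{Wei82} A.~Weil, \emph{Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
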